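# Asymptotic normality of maximum likelihood for stochastic blockmodels of bounded or slowly growing degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Likelihood theory for the stochastic blockmodel has required the expected degree to grow faster than $\log n$, so that every latent label can be recovered. We show that it is enough for the expected degree to exceed a constant. Under this condition we obtain a Gaussian approximation to the likelihood ratio that is uniform over the parameter space. Subject to a condition on label symmetries, it yields asymptotic normality and efficiency of maximum likelihood, and Wilks' theorem. The likelihood ratio is equivalent to the one with observed labels if and only if the degree diverges, however slowly. At bounded degree we identify the missing information and find its exact exponential order. We also prove asymptotic normality of the variational estimate down to half the exact recovery threshold.

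## 1. Introduction

In many observed networks a typical vertex has few neighbors, even when the number $n$ of vertices is very large. If such a network is described by a stochastic blockmodel, many of its vertices cannot be classified correctly by any method. One would still like to estimate the parameters and to attach confidence regions to them.

Existing likelihood theory does not cover this situation. Celisse, Daudin and Pierre (2012) obtained consistency results for dense graphs. Bickel, Choi, Chang and Zhang (2013) assumed that the expected degree $\lambda_n$ satisfies $\lambda_n/\log n\to\infty$. They showed that the likelihood ratio then behaves as if the labels were observed, and deduced asymptotic normality. Their approach was extended to valued bipartite data by Brault, Keribin and Mariadassou (2020), who pointed out the role of label symmetries, and to sampled networks by Mariadassou and Tabouy (2020). These proofs show that the true labeling dominates the sum defining the likelihood, so they require exact recovery to be possible. The limit theorems of Tang, Cape and Priebe (2022) for spectral estimates assume $\lambda_n\gg\sqrt n$.

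Less is known for sparser graphs. For $\lambda_n\to\infty$, Liu, Wang and Yue (2026) show that variational EM attains the optimal misclassification exponent and estimates the edge probabilities with relative error $O_P(\lambda_n^{-1/2})$. At bounded degree, Decelle et al. (2011) studied likelihood estimation by the nonrigorous cavity method. Mossel, Neeman and Sly (2015) gave consistent estimates from cycle counts for two symmetric classes, and Ghandali (2026) studies the Fisher information in the symmetric model, in particular that carried by cycle counts. We know of no limit distribution for the maximum likelihood estimate below the exact recovery threshold.

In this paper we replace the condition $\lambda_n/\log n\to\infty$ by $\lambda_n\ge\lambda_*$, where $\lambda_*$ is a constant. The likelihood may then be spread over exponentially many labelings. We control it by showing that two independent draws from the posterior differ only on small connected sets, which can be exchanged between the draws almost independently.

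## 2. Preliminaries

### 2.1. Stochastic blockmodel

Fix $K\ge2$. The labels $Z_1,\dots,Z_n$ are i.i.d. with law $\pi$ on $[K]$. Given the labels, the edge indicators $A_{ij}=A_{ji}$, $i<j$, are independent with means $H(Z_i,Z_j)$, where $H$ is symmetric.

For $z\in[K]^n$, let $n_a(z)$ count the vertices with label $a$. Let $n_{ab}(z)$ count the unordered pairs of vertices with labels $a,b$, and let $O_{ab}(z)$ count the edges among those pairs. Put

$$p(A\mid z,H)=\prod_{a\le b}H(a,b)^{O_{ab}}\{1-H(a,b)\}^{n_{ab}-O_{ab}}.$$

In the terminology of Bickel et al. (2013), the complete graph model (CGM) observes $(Z,A)$ and the graph model (GM) observes only $A$. Their likelihoods are

$$f(z,A;\theta)=p(A\mid z,H)\prod_a\pi(a)^{n_a},\qquad g(A;\theta)=\sum_z f(z,A;\theta).$$

We use the parameter $\theta=(\varpi,\nu)\in\mathbb R^d$, $d=K-1+K(K+1)/2$, where

$$\varpi(a)=\log\frac{\pi(a)}{\pi(K)}\quad(a<K),\qquad \nu(a,b)=\log\frac{H(a,b)}{1-H(a,b)}\quad(a\le b).$$

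**Standing assumptions.** The data are generated by $\theta_0$, corresponding to $\pi_0$ and $H_0=\rho_nS_0$. Both $\pi_0$ and $S_0$ are fixed and have positive entries, the rows of $S_0$ are distinct, and $\pi_0^TS_0\pi_0=1$. With $\lambda_n=n\rho_n$, we assume

$$\lambda_n\to\bar\lambda\in(0,\infty],\qquad \rho_n\to\bar\rho,\qquad \bar\rho\max_{a,b}S_0(a,b)<1.$$

Local coordinates are given by

$$h(\theta)=\big(\sqrt n(\varpi-\varpi_0),\ \sqrt{n\lambda_n}(\nu-\nu_0)\big),$$

and $h\mapsto\theta_h$ denotes the inverse map.

**Relabeling and submodels.** A permutation $\sigma$ of $[K]$ acts on labelings, and acts linearly on $\mathbb R^d$, so that $f(\sigma z,A;\sigma\theta)=f(z,A;\theta)$. Let $\mathrm{Aut}$ be the group of permutations fixing $(\pi_0,S_0)$. If $\sigma\in\mathrm{Aut}$, then $\sigma\theta_h=\theta_{\sigma h}$. Otherwise $|h(\sigma\theta_h)|\to\infty$, uniformly for bounded $h$.

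Call a linear subspace $\Theta=\Theta_\varpi\times\Theta_\nu$ of $\mathbb R^d$ *admissible* if it contains $\theta_0$, is invariant under all relabelings, and is fixed pointwise by $\mathrm{Aut}$. The full model is admissible in the generic case where $\mathrm{Aut}$ is trivial. The planted partition model, with uniform $\pi$ and with one within-class and one between-class probability, is admissible whenever it contains $\theta_0$.

**Separation of the classes.** For $t\in[0,1]$ let

$$\kappa_t(a,b)=\sum_e\pi_0(e)\big\{(1-t)S_0(a,e)+tS_0(b,e)-S_0(a,e)^{1-t}S_0(b,e)^t\big\},$$

and put $\kappa=\min_{a\ne b}\max_t\kappa_t(a,b)>0$. This is the Chernoff–Hellinger divergence of Abbe and Sandon (2015), who showed that the threshold for exact recovery is $\kappa\lambda_n=\log n$.

### 2.2. Maximum likelihood and variational estimates

The estimates $\hat\theta^{\rm ML}$ and $\hat\theta^{\rm CGM}$ maximize $g(A;\cdot)$ and $f(Z,A;\cdot)$ over the model under consideration. No compactness restriction is imposed. In the full model, $\hat\theta^{\rm CGM}$ corresponds to the ratios $n_a(Z)/n$ and $O_{ab}(Z)/n_{ab}(Z)$.

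The variational estimate $\hat\theta^{\rm VAR}$ of Daudin, Picard and Robin (2008) is obtained by maximizing

$$J(q,\theta)=\sum_z q(z)\log\frac{f(z,A;\theta)}{q(z)}$$

over product distributions $q$ on $[K]^n$ and over all $(\pi,H)$, boundary values included.

## 3. Results

### 3.1. Asymptotic normality under the CGM blockmodel

The gradient of $\log f(z,A;\theta)$ in local coordinates is

$$s_\theta(z)=\left(\Big(\frac{n_a-n\pi(a)}{\sqrt n}\Big)_{a<K},\ \Big(\frac{O_{ab}-n_{ab}H(a,b)}{\sqrt{n\lambda_n}}\Big)_{a\le b}\right).$$

The negative Hessian $I_n(z,\theta)$ is block diagonal, with blocks

$$\big(\pi(a)\delta_{ab}-\pi(a)\pi(b)\big)_{a,b<K},\qquad \operatorname{diag}\Big(\frac{n_{ab}H(a,b)\{1-H(a,b)\}}{n\lambda_n}\Big)_{a\le b}.$$

If $n_a(z)/n\to\pi_0(a)$ for every $a$ and $h$ stays bounded, then $I_n(z,\theta_h)$ converges to a positive definite matrix $I_c$, the complete information. Write

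$$r_h(z)=\frac{f(z,A;\theta_h)}{f(z,A;\theta_0)},\qquad Q(h;y,I)=\exp\big(h^Ty-\tfrac12h^TIh\big).$$

The following facts are standard.

**Lemma 1.** *The vector $s_{\theta_0}(Z)$ has bounded second moment and converges in law to $N(0,I_c)$. Moreover,*

$$\sup_h|r_h(Z)-Q(h;s_{\theta_0}(Z),I_c)|=o_P(1),$$

*and $r_h(Z)$ is uniformly integrable for each fixed $h$.*

*Proof.* The counts $n_a$ are multinomial. Given $Z$, the $O_{ab}$ are independent binomials whose variances diverge in probability. This gives the first assertion. Taylor's formula gives the approximation on bounded sets, and concavity of $h\mapsto\log r_h(Z)$ extends it to all $h$. Finally, $r_h(Z)$ is nonnegative with mean one, and its limit in law also has mean one. ∎

### 3.2. Asymptotic normality of maximum likelihood under the GM blockmodel

The main theorem says that the GM likelihood ratio has the same Gaussian form, with a possibly smaller information matrix. Sums over $\sigma$ run over all permutations of $[K]$.

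**Theorem 1.** *There is a finite $\lambda_*=\lambda_*(\pi_0,S_0)$ such that the following hold whenever $\bar\lambda\in[\lambda_*,\infty]$.*

*(i) There are a positive semidefinite matrix $V(\bar\lambda)$, with $I=I_c-V(\bar\lambda)$ positive definite, and random vectors $\Delta_n$ converging in law to $N(0,I)$, such that*

$$\sup_{\theta\in\mathbb R^d}\left|\frac{g(A;\theta)}{g(A;\theta_0)}-\frac1{|\mathrm{Aut}|}\sum_\sigma Q\big(h(\sigma\theta);\Delta_n,I\big)\right|=o_P(1).\tag{1}$$

*(ii) If $\bar\lambda=\infty$, then $V=0$, one may take $\Delta_n=s_{\theta_0}(Z)$, and*

$$\sup_{\theta\in\mathbb R^d}\left|\frac{g(A;\theta)}{g(A;\theta_0)}-\frac1{|\mathrm{Aut}|}\sum_\sigma\frac{f(Z,A;\sigma\theta)}{f(Z,A;\theta_0)}\right|=o_P(1).\tag{2}$$

*(iii) If $\bar\lambda<\infty$, then $V(\bar\lambda)\ne0$ and (2) is false. The matrix $V(\bar\lambda)$ is given by formula (17) below in terms of a Galton–Watson tree, and*

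$$\lim_{\bar\lambda\to\infty}\bar\lambda^{-1}\log\|V(\bar\lambda)\|=-\kappa.$$

When $\mathrm{Aut}$ is trivial, at most one term of the sum in (2) is non-negligible, so the sum may be replaced by a maximum. Part (ii) is then Theorem 1 of Bickel et al. (2013), with $\lambda_n/\log n\to\infty$ weakened to $\lambda_n\to\infty$. Part (iii) shows that no constant degree, however large, suffices for that conclusion.

Some lower bound on $\bar\lambda$ is needed in part (i). For two equally likely classes with edge probabilities $a/n$ and $b/n$, no consistent estimate exists when $(a-b)^2<2(a+b)$ (Mossel, Neeman and Sly, 2015).

Theorem 1 is proved in the Appendix. It has the following consequence for estimation.

**Theorem 2.** *Let $\bar\lambda\in[\lambda_*,\infty]$, and let $\Theta$ be admissible. Let the columns of $P$ be a basis of $\Theta$, and put $\Sigma=P(P^TIP)^{-1}P^T$. With probability tending to one, the maximum likelihood estimate over $\Theta$ exists. After a suitable relabeling,*

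$$h(\hat\theta^{\rm ML})=\Sigma\Delta_n+o_P(1)\ \xrightarrow{d}\ N(0,\Sigma).$$

*In the full model $\Sigma=I^{-1}$. If $\lambda_n\to\infty$, then $h(\hat\theta^{\rm ML})-h(\hat\theta^{\rm CGM})=o_P(1)$.*

*Proof.* By (1), every $\theta$ with $g(A;\theta)\ge g(A;\theta_0)$ has a relabeling whose local coordinates lie in one ball of radius $O_P(1)$. By continuity the maximum over $\Theta$ is attained, and we may relabel so that $h(\hat\theta^{\rm ML})=O_P(1)$.

We have $\theta_h\in\Theta$ exactly when $h\in\Theta$. For bounded $h\in\Theta$, the terms of (1) with $\sigma\in\mathrm{Aut}$ coincide and the others tend to zero. Hence, uniformly on bounded subsets of $\Theta$,

$$\log\frac{g(A;\theta_h)}{g(A;\theta_0)}=h^T\Delta_n-\tfrac12h^TIh+o_P(1).\tag{3}$$

The quadratic is strictly concave and is maximized over $\Theta$ at $\Sigma\Delta_n$, which proves the expansion. The same argument applies to $\hat\theta^{\rm CGM}$ by Lemma 1, and Theorem 1(ii) gives the last assertion. ∎

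Admissibility cannot simply be dropped. Suppose that the full model is fitted to a planted partition with $K=2$ and $\lambda_n\to\infty$. In suitable coordinates $u$ for the asymmetric directions, the approximation in (1) contains the factor $\cosh(u^T\xi)e^{-|u|^2/2}$, with $\xi$ asymptotically standard normal. This factor is maximized at $u=0$ whenever $|\xi|\le1$, so the limit law of $\hat u$ has an atom.

### 3.3. Asymptotic normality of variational estimates under the GM blockmodel

For a labeling $z$ and a set $F$ of vertices, define

$$D(z)=\{i:z_i\ne Z_i\},\qquad v(F)=|F|+\lambda_n^{-1}\sum_{i\in F}\deg(i),\qquad \phi(z)=\min_\sigma v(D(\sigma z)).$$

The next lemma is a by-product of the proof of Theorem 1, and is proved at the end of the Appendix.

**Lemma 2.** *If $\rho_n\to0$ and $\liminf\kappa\lambda_n/\log n>1/2$, then*

$$\log\sup_\theta\sum_z\frac{f(z,A;\theta)}{f(Z,A;\theta_0)}e^{\phi(z)/3}=o_P\big(\sqrt{n/\lambda_n}\big).$$

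**Theorem 3.** *Under the conditions of Lemma 2, in the full model and after a suitable relabeling, $h(\hat\theta^{\rm VAR})-h(\hat\theta^{\rm CGM})=o_P(1)$. Thus $h(\hat\theta^{\rm VAR})$ converges in law to $N(0,I_c^{-1})$.*

*Proof.* Let $(q,\theta)$ maximize $J$. Comparison with the point mass at $Z$ gives $J(q,\theta)\ge\log f(Z,A;\theta_0)$. Jensen's inequality gives

$$J(q,\theta)+\tfrac13\mathbb E_q\phi\le\log\sum_zf(z,A;\theta)e^{\phi(z)/3}.$$

By continuity, Lemma 2 also covers boundary parameters. Hence $\mathbb E_q\phi=o_P(\sqrt{n/\lambda_n})$.

Put $\epsilon=\min_a\pi_0(a)/4$. The following statements hold with probability tending to one. By Markov's inequality we can relabel $(q,\theta)$ so that $q\{|D(z)|\le\epsilon n/4\}\ge1/(2K!)$. Since $q$ is a product measure, Hoeffding's inequality then gives $q\{|D(z)|>\epsilon n\}\le e^{-cn}$ for some $c>0$.

If $|D(z)|\le\epsilon n$, then $|D(\sigma z)|\ge\epsilon n$ for every $\sigma\ne\mathrm{id}$. Since $v([n])\le3n$, this implies $v(D(z))\le3\phi(z)/\epsilon$. Therefore $\mathbb E_qv(D(z))=o_P(\sqrt{n/\lambda_n})$.

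Replacing $Z$ by $z$ changes $n_a$, $n_{ab}$ and $O_{ab}$ by at most $v(D(z))$ times $1$, $n$ and $\lambda_n$, respectively. At $Z$ these counts have orders $n$, $n^2$ and $n\lambda_n$. The maximizer of $J(q,\cdot)$ is

$$\pi(a)=\mathbb E_qn_a/n,\qquad H(a,b)=\mathbb E_qO_{ab}/\mathbb E_qn_{ab},$$

so it agrees with the CGM estimate up to relative error $o_P((n\lambda_n)^{-1/2})$. ∎

For the class proportions, the analogous conclusion for the output of variational EM follows from the risk bound of Liu, Wang and Yue (2026).

## 4. Some statistical applications

Assume the conditions of Theorem 2.

**Likelihood ratio tests and confidence regions.** Substituting the estimate into (3) gives

$$2\log\frac{g(A;\hat\theta^{\rm ML})}{g(A;\theta_0)}=\Delta_n^T\Sigma\Delta_n+o_P(1)\ \xrightarrow{d}\ \chi^2_{\dim\Theta}.$$

The usual likelihood ratio region therefore has correct asymptotic coverage, from bounded degree up to dense graphs. It requires no estimate of $V$.

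**Standard errors.** If $\lambda_n\to\infty$, standard errors computed from $I_c$ are valid. In the full model at bounded degree, $I^{-1}-I_c^{-1}$ is positive semidefinite and nonzero. These standard errors are then too small for some contrasts, and the largest relative discrepancy is $e^{-\kappa\bar\lambda+o(\bar\lambda)}$.

**Efficiency.** Equation (3) is local asymptotic normality of the GM blockmodel. By the convolution theorem (van der Vaart, 1998, Chapters 8 and 9), the limit law of any regular estimate is the convolution of $N(0,\Sigma)$ with another law. Maximum likelihood attains this bound.

## 5. Conclusions

Likelihood inference for blockmodels does not depend on recovering the labels.

1. If the expected degree diverges at any rate, hiding the labels causes no first-order loss of information.
2. If the expected degree is a large constant, information is lost. Maximum likelihood over an admissible model nevertheless remains $\sqrt n$-consistent, asymptotically normal and efficient.

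**Discussion.** Three questions are left open.

1. Our constant $\lambda_*$ is not optimized. For two symmetric classes, one may ask whether Theorem 2 holds whenever $(a-b)^2>2(a+b)$.
2. We do not claim that the constant $1/2$ in Theorem 3 is sharp.
3. The results concern global maximizers. They do not provide a polynomial-time efficient estimate at bounded degree.

## Appendix: Proof of Theorem 1

The proof draws on several known devices. The Hessian of a marginal likelihood is expressed by the identity of Louis (1982). Writing the observed likelihood ratio as a conditional expectation of the complete one is the viewpoint of Le Cam and Yang (1988). Part 2 is a form of the Nishimori identity, and Part 3 is a Peierls argument. Exchanging disagreement clusters is a technique from the theory of Gibbs measures (van den Berg, 1993; Sheffield, 2005). Comparison with a tree whose distant labels are revealed was used for label recovery by Mossel, Neeman and Sly (2016).

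We abbreviate $\rho=\rho_n$, $\lambda=\lambda_n\le n$ and $f(z;\theta)=f(z,A;\theta)$. Positive constants $c,C,C_0,C_1$ depend only on $(\pi_0,S_0,\bar\rho)$, and $c,C$ may change from line to line. Throughout, $n$ is large and $\lambda$ exceeds a large constant of the same kind. Since $\bar\rho=0$ when $\bar\lambda<\infty$, these requirements define $\lambda_*(\pi_0,S_0)$.

We write "whp" for "with probability tending to one". Call $Z$ *regular* if $\max_a|n_a(Z)/n-\pi_0(a)|\le n^{-1/4}$, which holds whp. The symbol $\mathbb E_Z$ denotes expectation given a regular $Z$. With $W=-\log(1-H)$ entrywise,

$$\log f(z;\theta)=\sum_i\log\pi(z_i)+\sum_{i<j}A_{ij}\nu(z_i,z_j)-\sum_{i<j}W(z_i,z_j).\tag{4}$$

### Part 1: Localization

For a constant $C_0\ge1$, let

$$\Omega=\{z:|D(z)|\le C_0n/\lambda\},\qquad U=\{\theta:\|h(\theta)\|_\infty\le C_0\sqrt n\}.$$

**Lemma 3.** *For a suitable $C_0$, the following holds whp. Every pair $(z,\theta)$ with $f(z;\theta)\ge(eK)^{-n}f(Z;\theta_0)$ satisfies $(\sigma z,\sigma\theta)\in\Omega\times U$ for some $\sigma$.*

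*Proof.* Put

$$d^2(z,H)=\sum_{i<j}\big(\sqrt{H(z_i,z_j)}-\sqrt{H_0(Z_i,Z_j)}\big)^2.$$

For fixed $(z,H)$, independence of the edges gives

$$\mathbb E_Z\{p(A\mid z,H)/p(A\mid Z,H_0)\}^{1/2}\le e^{-d^2(z,H)/2}.$$

For each $z$, the matrix $\hat H_z=(O_{ab}/n_{ab})$, with $0/0=0$, has at most $n^{2K^2}$ possible values. Markov's inequality and a union bound over $z$ and these values show that whp, for all $z$,

$$\log\frac{p(A\mid z,\hat H_z)}{p(A\mid Z,H_0)}\le Cn-d^2(z,\hat H_z).$$

Kullback–Leibler divergence dominates squared Hellinger distance, so for every $H$,

$$\log\frac{p(A\mid z,\hat H_z)}{p(A\mid z,H)}\ge\sum_{i<j}\Big(\sqrt{\hat H_z(z_i,z_j)}-\sqrt{H(z_i,z_j)}\Big)^2.$$

Combining the two bounds by the triangle inequality, and using $\prod_i\pi_0(Z_i)\ge e^{-Cn}$, we obtain

$$\log\frac{f(z;\theta)}{f(Z;\theta_0)}\le Cn-\tfrac12d^2(z,H)-\sum_an_a(z)\log\frac1{\pi(a)}.$$

A pair as in the lemma therefore satisfies

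$$d^2(z,H)\le Cn,\qquad \sum_an_a(z)\log\frac1{\pi(a)}\le Cn.\tag{5}$$

Let $\psi(a)$ be a most frequent value of $z_i$ among the vertices with $Z_i=a$. It occurs at least $cn$ times among them. The first inequality in (5) gives

$$\big|\sqrt{H(\psi(a),\psi(b))/\rho}-\sqrt{S_0(a,b)}\big|\le C\lambda^{-1/2}\quad\text{for all }a,b.$$

The rows of $S_0$ are distinct, so $\psi$ is injective for large $\lambda$. Relabel so that it is the identity. The last display then yields $\|\nu-\nu_0\|_\infty\le C\lambda^{-1/2}$.

For each $i\in D(z)$, choose $b$ with $S_0(z_i,b)\ne S_0(Z_i,b)$. There are at least $cn$ vertices $j$ with $z_j=Z_j=b$, and each pair $ij$ contributes at least $c\rho$ to $d^2(z,H)$. Hence $|D(z)|\le Cn/\lambda$. In particular $n_a(z)\ge cn$, and (5) gives $\pi(a)\ge c$ for all $a$. ∎

Fix this $C_0$. On $U$ we have, entrywise,

$$\pi\ge c,\qquad c\rho\le H\le C\rho,\qquad 1-H\ge c,\qquad |W-W_0|\le C\rho\lambda^{-1/2}.$$

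Define

$$G(\theta)=\sum_{z\in\Omega}f(z;\theta),\qquad \ell(h)=\log\frac{G(\theta_h)}{G(\theta_0)},\qquad \mu_\theta(z)=\frac{f(z;\theta)1\{z\in\Omega\}}{G(\theta)}.$$

We write $\langle\cdot\rangle_\theta$ for the average over independent draws $z,z'$ from $\mu_\theta$, with $(Z,A)$ held fixed.

The sets $\sigma\Omega$ are at mutual Hamming distance at least $cn$, and so are disjoint. By Lemma 3, whp and for all $\theta$,

$$0\le g(A;\theta)-\sum_\sigma G(\sigma\theta)1\{\sigma\theta\in U\}\le e^{-n}G(\theta_0).\tag{6}$$

### Part 2: The true labeling as a posterior draw

Let $\hat z(A)$ maximize $f(\cdot;\theta_0)$. Divide $[K]^n$ into cells according to which relabeling $\sigma\hat z$ is nearest, breaking all ties by fixed rules. Let $\mathcal C$ be the cell containing $Z$, and let $\mathcal F$ be generated by $(A,\mathcal C)$. The partition depends only on $A$. Hence the conditional law $\tilde\mu$ of $Z$ given $\mathcal F$ is $f(\cdot;\theta_0)$ normalized on $\mathcal C$.

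By Lemma 3, whp each set $\sigma\Omega$ contains exactly one relabeling of $\hat z$. The diameters of these sets are smaller than their mutual distances, so $\mathcal C$ contains $\Omega$ and misses the other sets $\sigma\Omega$. Lemma 3 now shows that whp

$$\Omega\subset\mathcal C,\qquad\sum_{z\in\mathcal C\setminus\Omega}\sup_\theta f(z;\theta)\le e^{-n}G(\theta_0).\tag{7}$$

In particular, $\tilde\mu$ and $\mu_{\theta_0}$ are then within $e^{-n}$ in total variation.

Let $Z'$ be drawn from $\tilde\mu$, conditionally independently of $Z$ given $\mathcal F$. Let $z,z'$ be drawn from $\mu_{\theta_0}$. We obtain the following transfer principle.

**(T)** *Jointly with $(A,\mathcal C)$, the laws of $(Z,Z')$, $(Z,z)$ and $(z,z')$ differ by $o(1)$ in total variation.*

Set $\Delta_n=\nabla\ell(0)=\langle s_{\theta_0}\rangle_{\theta_0}$. Since $|s_\theta|^2\le Cn^3$ always, (7) gives

$$\Delta_n=\mathbb E[s_{\theta_0}(Z)\mid\mathcal F]+o_P(1).\tag{8}$$

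By Lemma 1, $\Delta_n$ is tight.

### Part 3: Errors form small components

Connectivity refers to the graph $A$. For a vertex set $\gamma$, let $\partial\gamma$ be the set of its neighbors outside $\gamma$.

Take disjoint nonempty sets $\gamma_1,\dots,\gamma_k$, with sizes $m_l$ and union $F$, and take $x\in\Omega$ with $D(x)\subset F$. If every $\gamma_l$ is connected, let $\mathcal E$ be the set of $z\in\Omega$ that equal $x$ on each $\gamma_l$ and equal $Z$ on each $\partial\gamma_l$. Otherwise let $\mathcal E$ be empty.

**Lemma 4.** *For any $t_1,\dots,t_k\in[0,1]$,*

$$\mathbb E_Z\Big[e^{v(F)}\sup_{\theta\in U}\mu_\theta(\mathcal E)\Big]\le\prod_{l=1}^km_l^{m_l-2}\rho^{m_l-1}\exp\Big\{C\lambda^{3/4}m_l-\lambda\sum_{i\in\gamma_l}\kappa_{t_l}(Z_i,x_i)\Big\}.$$

*Proof.* Let $x^l$ equal $x$ on $\gamma_l$ and $Z$ elsewhere, and put $R_l=p(A\mid x^l,H_0)/p(A\mid Z,H_0)$. Suppose $z\in\Omega$ equals $x$ on $\gamma_l$ and $Z$ on $\partial\gamma_l$. Let $z^\circ\in\Omega$ be obtained by resetting $z$ to $Z$ on $\gamma_l$. We claim that, for $\theta\in U$,

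$$f(z;\theta)/f(z^\circ;\theta)\le R_l\,e^{C\sqrt\lambda\,v(\gamma_l)}.\tag{9}$$

To see this, compare the logarithm of the left side with $\log R_l$ using (4). The terms in $\pi$ contribute at most $Cm_l$. Replacing $\nu$ by $\nu_0$ costs at most $C\lambda^{-1/2}\sum_{i\in\gamma_l}\deg(i)$, and the edge terms then agree exactly. Replacing $W$ by $W_0$ costs at most $C\sqrt\lambda\,m_l$. The remaining terms differ only on pairs joining $\gamma_l$ to $D(z)\setminus\gamma_l$, which contribute at most $C\rho m_l|D(z)|\le Cm_l$. This proves (9).

Resetting any chosen subfamily of the $\gamma_l$, one set at a time, is an injection from $\mathcal E$ into $\Omega$, and (9) applies at each step. Choosing the best subfamily gives

$$\sup_{\theta\in U}\mu_\theta(\mathcal E)\le\prod_l\min\big\{1,R_le^{C\sqrt\lambda v(\gamma_l)}\big\}\le e^{C\sqrt\lambda v(F)}\prod_lR_l^{t_l}.$$

Multiply by $e^{v(F)}$. Apart from a factor $e^{C\sqrt\lambda|F|}$, the result is bounded by a product of independent factors, one for each of the at most $n|F|$ pairs meeting $F$. Their expectations are bounded as follows.

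- A pair with no endpoint in $D(x)$ contributes at most $e^{C\rho/\sqrt\lambda}$.
- A pair with both endpoints in $D(x)$ contributes at most $e^{C\rho}$. There are at most $C_0n|F|/\lambda$ such pairs.
- Suppose $i\in D(x)\cap\gamma_l$ and $j\notin D(x)$. Write $\alpha=H_0(Z_i,Z_j)$, $\beta=H_0(x_i,Z_j)$ and $t=t_l$. By the weighted arithmetic–geometric mean inequality, the pair contributes at most
$$\alpha^{1-t}\beta^te^{C/\sqrt\lambda}+(1-\alpha)^{1-t}(1-\beta)^t\le\exp\big\{-(1-t)\alpha-t\beta+\alpha^{1-t}\beta^t+C\rho/\sqrt\lambda\big\}.$$

Since $Z$ is regular and $x\in\Omega$, the last exponents sum over $j\notin D(x)$ to at most $-\lambda\kappa_t(Z_i,x_i)+C\lambda^{3/4}$.

Finally, $\mathcal E$ is empty unless each $\gamma_l$ has a spanning tree in $A$. There are $m_l^{m_l-2}$ possible trees. Requiring a given pair to be an edge makes its contribution at most $C\rho$. Each bound listed above is at least $c$, so this requirement multiplies the bound by at most $C\rho$. Summing over the trees proves the lemma. ∎

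Call a pair $(z,z')\in\Omega^2$ *good* if $\sum_\gamma v(\gamma)^2\le n/\lambda^2$, where $\gamma$ ranges over the components of $D(z)\cup D(z')$.

**Lemma 5.** *Let $b_n=n\exp(-\kappa\lambda+C_1\lambda^{3/4})$, with $C_1$ large enough. With $\gamma$ ranging over the components of $D(z)$,*

$$\mathbb E_Z\sup_U\Big\langle\sum_\gamma e^{v(\gamma)}\Big\rangle_\theta\le b_n,\qquad \mathbb E_Z\sup_U\Big\langle\sum_{|\gamma|\ge2}e^{v(\gamma)}\Big\rangle_\theta\le ne^{-(\kappa+c)\lambda},\tag{10}$$

$$\mathbb E_Z\sup_U\big\langle e^{v(D(z))}\big\rangle_\theta\le e^{b_n}.\tag{11}$$

*Moreover, whp $\sup_U\mu_\theta^{\otimes2}\{(z,z')\text{ is not good}\}\le n^{-5}$.*

*Proof.* For $a\ne b$, the function $t\mapsto\kappa_t(a,b)$ is strictly concave and vanishes at $0$ and $1$. Hence $\kappa'=\min_{a\ne b}\kappa_{1/2}(a,b)$ satisfies $2\kappa'>\kappa$.

Apply Lemma 4 with the optimal $t_l$ for singletons and with $t_l=1/2$ for larger sets, and sum over the $x$ with $D(x)=F$. This gives

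$$\mathbb E_Z\Big[e^{v(F)}\sup_U\big\langle1\{\gamma_1,\dots,\gamma_k\text{ are components}\}\big\rangle_\theta\Big]\le\prod_l\omega(\gamma_l)\tag{12}$$

for deterministic weights $\omega$. We have $\binom nm m^{m-2}\rho^{m-1}\le ne^m\lambda^{m-1}$. The total weight of the singletons is therefore at most $ne^{-\kappa\lambda+C\lambda^{3/4}}$, and that of the sets of size $m\ge2$ is at most $ne^{-m(\kappa'\lambda-C\lambda^{3/4})}$. The case $k=1$ proves (10). For (11), expand $e^{v(D(z))}\le\prod_\gamma(1+e^{v(\gamma)})$ and apply (12), obtaining the bound $\exp\sum_\gamma\omega(\gamma)$.

Now let the $\gamma_l$ be components of $D(z)\cup D(z')$. Both labelings equal $Z$ on every $\partial\gamma_l$, and one of them differs from $Z$ on at least half of $F$. Apply Lemma 4 to that labeling, with all $t_l=1/2$. It shows that (12) also holds for these components, with new weights of total at most

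$$n\sum_{m\ge1}e^{-m(\kappa'\lambda/2-C\lambda^{3/4})}\le ne^{-c\lambda}.$$

Let $\delta_n=\mathbb E_Z\sup_U\mu_\theta^{\otimes2}\{\text{not good}\}$. A pair that is not good has at least one component, so $\delta_n\le ne^{-cn^{1/8}}$ if $\lambda>n^{1/8}$.

Suppose instead that $\lambda\le n^{1/8}$. Pairs having a component with $v(\gamma)>\sqrt n/2$ contribute at most $ne^{-\sqrt n/2}$ to $\delta_n$. For $0\le v\le\sqrt n/2$ we have $e^{v^2/\sqrt n}\le1+3e^v/\sqrt n$. Apply Markov's inequality to $\prod_\gamma e^{v(\gamma)^2/\sqrt n}$ and expand the product as before. The remaining pairs contribute at most

$$\exp\{-\sqrt n\,\lambda^{-2}+3\sqrt n\,e^{-c\lambda}\}\le e^{-n^{1/4}/2}.$$

In both cases $\delta_n=o(n^{-5})$, and Markov's inequality finishes the proof. ∎

### Part 4: Exchanging clusters

Differentiating $\ell$ twice gives Louis' identity

$$-\nabla^2\ell(h)=\langle I_n(z,\theta_h)\rangle_{\theta_h}-V_n(\theta_h),\qquad V_n(\theta)=\operatorname{Cov}_{\mu_\theta}(s_\theta).\tag{13}$$

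We express $V_n$ through a sum with random signs.

The *clusters* of a pair $(z,z')$ are the components of $\{i:z_i\ne z_i'\}$. Put $N(z)=(n_a(z))_{a\le K}$ and $T(z)=(N(z),(O_{ab}(z))_{a\le b})$. An edge meets at most one cluster, so

$$T(z)-T(z')=\sum_\gamma\tau_\gamma,$$

where $\tau_\gamma$ is the contribution of the vertices in $\gamma$ and the edges meeting $\gamma$. Let $y_\gamma$ consist of its first $K$ coordinates. Then $|y_\gamma|^2\le2|\gamma|^2$ and $|\tau_\gamma|\le C\lambda v(\gamma)$.

To *swap* a cluster is to exchange $z$ and $z'$ on it. A swap reverses the sign of that $\tau_\gamma$ and leaves the others unchanged. It preserves the clusters, the set $D(z)\cup D(z')$, and $T(z)+T(z')$. A good pair has $|D(z)\cup D(z')|\le n/\lambda^2$, so all its swaps lie in $\Omega^2$ and are good. The good pairs thus split into orbits, and the members of an orbit are indexed by signs $\varepsilon_\gamma=\pm1$.

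The last sum in (4) equals $\frac12N^TWN$ plus a linear function of $N$. By the parallelogram law, $f(z;\theta)f(z';\theta)$ is proportional on each orbit to

$$w=\exp(-\tfrac14Y^TWY),\qquad Y=N(z)-N(z')=\sum_\gamma\varepsilon_\gamma y_\gamma.\tag{14}$$

Put $X=(2n)^{-1/2}\{T(z)-T(z')\}$ and $\bar n_a=\{n_a(z)+n_a(z')\}/2$. A direct calculation gives $s_\theta(z)-s_\theta(z')=\sqrt2L_nX$, where

$$(L_nx)_a=x_a\quad(a<K),\qquad (L_nx)_{ab}=\frac1{\sqrt\lambda}\Big\{x_{ab}-H(a,b)\frac{\bar n_ax_b+\bar n_bx_a-\delta_{ab}x_a}{1+\delta_{ab}}\Big\}.$$

The map $L_n$ is constant on each orbit, and $|L_n\tau_\gamma|\le C\sqrt\lambda\,v(\gamma)$ for $\theta\in U$. Since a covariance is half the second moment of the difference of two independent copies,

$$V_n(\theta)=\langle L_nXX^TL_n^T\rangle_\theta.$$

**Lemma 6.** *Whp, $\sup_{\theta\in U}\|V_n(\theta)\|\le C/\lambda$.*

*Proof.* Let $\mathbb E_\varepsilon$ denote the average over independent uniform signs. Fix a good orbit and put $\varsigma^2=\sum_\gamma|y_\gamma|^2$. Each cluster lies in a component of $D(z)\cup D(z')$, so the clusters also satisfy $\sum v(\gamma)^2\le n/\lambda^2$. Thus $\|W\|\varsigma^2\le C/\lambda\le1/2$.

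If $\varsigma=0$, then $w=1$. Otherwise, with $\xi$ a standard normal vector,

$$\mathbb E_\varepsilon e^{|Y|^2/(4\varsigma^2)}=\mathbb E_\xi\mathbb E_\varepsilon e^{\xi^TY/(\sqrt2\varsigma)}\le\det\Big(\mathrm{Id}-\frac{\sum y_\gamma y_\gamma^T}{2\varsigma^2}\Big)^{-1/2}\le\sqrt2.$$

Hence $\mathbb E_\varepsilon w^{\pm2}\le\sqrt2$. By Jensen's inequality $\mathbb E_\varepsilon w\ge2^{-1/4}$, so the density $w/\mathbb E_\varepsilon w$ has second moment at most $2$.

For any vectors $u_\gamma$ we have $\mathbb E_\varepsilon|\sum\varepsilon_\gamma u_\gamma|^4\le3(\sum|u_\gamma|^2)^2$. By Cauchy–Schwarz, the conditional mean of $|L_nX|^2$ on the orbit is at most

$$\frac{\sqrt6}{2n}\sum_\gamma|L_n\tau_\gamma|^2\le\frac{C\lambda}n\sum_\gamma v(\gamma)^2\le\frac C\lambda.$$

By Lemma 5, whp the pairs that are not good contribute at most $Cn^3n^{-5}\le C/\lambda$. ∎

On $\Omega\times U$ the eigenvalues of $I_n$ lie in $[c,C]$. By (13) and Lemma 6, for large $\lambda$ we therefore have, whp,

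$$c\,\mathrm{Id}\preceq-\nabla^2\ell(h)\preceq C\,\mathrm{Id}\qquad\text{whenever }\theta_h\in U.\tag{15}$$

### Part 5: The missing information at bounded degree

In this part $\bar\lambda<\infty$. We first prove a law of large numbers for

$$M_n(z,z')=\frac1{2n}\sum_\gamma\tau_\gamma\tau_\gamma^T.$$

Fix an integer $r$. If vertex $i$ lies in a cluster $\gamma$ with $|\gamma|+\sum_{k\in\gamma}\deg(k)\le r$, put $m_i^r(z,z')=\tau_\gamma\tau_\gamma^T/(2|\gamma|)$. Otherwise put $m_i^r=0$. This matrix is bounded in terms of $r$, and is determined by the graph and the two labelings on the ball $B_r(i)$ of radius $r$. Let $M_n^r=n^{-1}\sum_im_i^r$.

Consider the Galton–Watson tree in which the root $o$ has a label drawn from $\pi_0$, and a vertex of label $a$ has independent $\mathrm{Poisson}(\bar\lambda\pi_0(b)S_0(a,b))$ numbers of children of each label $b$. Denote its labels by $\zeta$. We use the standard branching approximation (see Bollobás, Janson and Riordan, 2007): the labeled balls of any fixed radius around two independent uniform vertices of $(A,Z)$ converge in total variation to those of two independent copies of this tree.

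Let $\zeta^R$ agree with $\zeta$ at depths greater than $R$. On the remaining vertices, let it be drawn with probability proportional to

$$\prod_{k:\ \mathrm{depth}(k)\le R}\pi_0(x_k)e^{-\bar\lambda(S_0\pi_0)(x_k)}\ \prod_{kl}S_0(x_k,x_l),\tag{16}$$

where the second product runs over edges with an endpoint at depth at most $R$. Put $M^{r,R}=\mathbb E\,m_o^r(\zeta,\zeta^R)$.

**Lemma 7.** *The limit $M=\lim_{r\to\infty}\lim_{R\to\infty}M^{r,R}$ exists, and $M_n(Z,Z')\to M$ in probability. Let $M^N$ be the upper left $K\times K$ block of $M$. As $\bar\lambda\to\infty$, both $\operatorname{tr}M$ and $\operatorname{tr}M^N$ are $e^{-\kappa\bar\lambda+o(\bar\lambda)}$.*

*Proof.* *Step 1: local resampling.* Let $i,j$ be independent uniform vertices, put $\Lambda_r=B_r(i)\cup B_r(j)$, and fix $R>r$. Draw $Z''$ from $\tilde\mu$ conditioned to agree with $Z$ outside $\Lambda_R$, independently of $Z'$. Given $(\mathcal F,i,j)$, the triple $(Z,Z'',Z')$ has probability function

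$$\frac{\tilde\mu(x)\tilde\mu(x'')\tilde\mu(x')\,1\{x''=x\text{ off }\Lambda_R\}}{\tilde\mu\{u:u=x\text{ off }\Lambda_R\}}.$$

In particular, $Z''$ and $Z'$ are conditionally independent draws from $\tilde\mu$.

Define an involution on triples as follows. If all clusters of $(x'',x')$ that meet $\Lambda_r$ are contained in $\Lambda_R$, swap them. Otherwise do nothing.

By (T) and Lemma 5, whp every swap of $(Z'',Z')$ stays in $\mathcal C^2$. In that case the involution multiplies the displayed probability by a ratio of two values of $w$ in (14). Here $Y=o_P(n)$, because $Z''$ and $Z'$ are each distributed as $Z$. The swap changes $Y$ by at most $C|\Lambda_R|=O_P(1)$, and $\|W_0\|=O(1/n)$. The ratio is therefore $1+o_P(1)$. The total variation distance between the law of the triple and that of its image equals $\mathbb E(1-\text{ratio})_+$, and so tends to zero.

If the containment condition fails, then $\Lambda_r$ meets the union $\mathcal B$ of the clusters of $(Z'',Z')$ having more than $R-r$ vertices. By (T) and (10), $\limsup_n\mathbb E|\mathcal B|/n\le C/(R-r)$. The pair $(i,j)$ is independent of $(A,Z'',Z')$, so the failure probability is at most

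$$\frac2n\,\mathbb E\sum_{k\in\mathcal B}|B_r(k)|\le2\big(\mathbb E|\mathcal B|/n\big)^{1/2}\big(\mathbb E|B_r(i)|^2\big)^{1/2}.$$

The last factor is bounded in $n$, by comparison with a branching process with $\mathrm{Binomial}(n,C\rho)$ offspring.

When the swap is performed, the new $Z''$ equals the old $Z'$ on $\Lambda_r$. Thus, jointly with $(A,Z,i,j)$, the laws of $Z'|_{\Lambda_r}$ and $Z''|_{\Lambda_r}$ differ in total variation by at most $\eta_r(R)+o(1)$, where $\eta_r(R)\to0$ as $R\to\infty$.

*Step 2: passage to the tree.* Whp every modification of $Z$ on $\Lambda_R$ lies in $\Omega\subset\mathcal C$. We also have

$$e^{\nu_0(a,b)}/\rho\to S_0(a,b),\qquad \sum_{l\notin\Lambda_R}W_0(a,Z_l)\xrightarrow{P}\bar\lambda(S_0\pi_0)(a),$$

and the pairs inside $\Lambda_R$ contribute $o_P(1)$ to the last sum in (4). Hence $(A,Z,Z'')$ near $i$ and $j$ converges to two independent trees labeled by $(\zeta,\zeta^R)$.

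In the Frobenius norm,

$$\mathbb E\|M_n^r(Z,Z')-M^{r,R}\|^2=\mathbb E\operatorname{tr}\big[\{m_i^r(Z,Z')-M^{r,R}\}\{m_j^r(Z,Z')-M^{r,R}\}\big].$$

With $Z''$ in place of $Z'$, the right side tends to zero. By Step 1, the upper limit of the left side is therefore at most $\eta_r(R)$ times a constant depending on $r$. It follows that $M^{r,R}$ is Cauchy in $R$, and that $M_n^r(Z,Z')$ converges in $L^2$ to its limit $M^r$.

We have the deterministic bounds

$$\operatorname{tr}M_n^r\le\frac{C\lambda^2}n\sum_\gamma e^{v(\gamma)},\qquad \|M_n-M_n^r\|\le\frac{C\lambda^3}{rn}\sum_\gamma e^{v(\gamma)}.$$

The clusters of $(Z,z)$ are the components of $D(z)$, so (T) and (10) apply to these sums. The first bound shows that the increasing sequence $M^r$ has a limit $M$ with $\operatorname{tr}M\le e^{-\kappa\bar\lambda+o(\bar\lambda)}$. The second shows that $M_n(Z,Z')\to M$ in probability.

*Step 3: the lower bound.* A singleton cluster has $|y_\gamma|^2=2$. Thus the trace of the upper left block of $M_n$ is at least the fraction of vertices in singleton clusters. By (T), (10) and Steps 1 and 2,

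$$\operatorname{tr}M^N\ge\liminf_{R\to\infty}\mathbb P(\zeta_o^R\ne\zeta_o)-e^{-(\kappa+c)\bar\lambda}.$$

Now $\zeta_o^R$ is a randomized guess of $\zeta_o$, based on the tree and on labels other than that of the root. For this problem the numbers of children of the root of each label are sufficient.

Take $a\ne b$ attaining $\kappa$, and let $P_a=\bigotimes_e\mathrm{Poisson}(\pi_0(e)S_0(a,e))$, with $P_b$ defined likewise. When $\zeta_o=a$, the child counts can be simulated by adding and thinning $m=\lceil\bar\lambda\rceil$ independent observations from $P_a$, and likewise for $b$. By Chernoff's (1952) theorem, the smallest sum of the two error probabilities of a test based on these observations is

$$\Big(\min_{0\le t\le1}\sum_xP_a(x)^{1-t}P_b(x)^t\Big)^{m+o(m)}=e^{-\kappa m+o(m)}.$$

Hence $\operatorname{tr}M^N\ge e^{-\kappa\bar\lambda-o(\bar\lambda)}$. ∎

Let $B=\operatorname{diag}(\bar\lambda S_0,0)$, a matrix of the same size as $M$. Let $L$ be given by

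$$(Lx)_a=x_a\quad(a<K),\qquad (Lx)_{ab}=\frac{x_{ab}}{\sqrt{\bar\lambda}}-\sqrt{\bar\lambda}\,S_0(a,b)\frac{\pi_0(a)x_b+\pi_0(b)x_a}{1+\delta_{ab}}.$$

By Lemma 7, $\|M\|\|B\|\le1/2$ for large $\bar\lambda$. We may therefore define

$$V(\bar\lambda)=LM^{1/2}\big(\mathrm{Id}+M^{1/2}BM^{1/2}\big)^{-1}M^{1/2}L^T.\tag{17}$$

Then $\frac23LML^T\preceq V(\bar\lambda)\preceq2LML^T$. The coordinates of each $y_\gamma$ sum to zero, so $M^N_{KK}\le(K-1)\sum_{a<K}M^N_{aa}$. Consequently,

$$K^{-1}\operatorname{tr}M^N\le\operatorname{tr}(LML^T)\le C\bar\lambda\operatorname{tr}M.$$

Lemma 7 now gives $\|V(\bar\lambda)\|=e^{-\kappa\bar\lambda+o(\bar\lambda)}$. We take $\lambda_*$ so large that $V(\bar\lambda)\ne0$ and $I_c-V(\bar\lambda)\succeq I_c/2$ for every finite $\bar\lambda\ge\lambda_*$.

**Lemma 8.** *For every fixed $h$, we have $V_n(\theta_h)\to V(\bar\lambda)$ and $\langle I_n(z,\theta_h)\rangle_{\theta_h}\to I_c$ in probability.*

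*Proof.* By (T), (10) and Lemma 7, draws $z,z'$ from $\mu_{\theta_0}$ satisfy, in probability,

$$M_n(z,z')\to M,\qquad \max_\gamma\frac{|\tau_\gamma|}{\sqrt n}\to0,\qquad \frac{N(z)}n\to\pi_0,\qquad \frac{N(z')}n\to\pi_0.\tag{18}$$

We transfer (18) to $\mu_{\theta_h}=e^{-\ell(h)}r_h\mu_{\theta_0}$. For any set $\mathcal A$ of pairs and any $u>0$,

$$\mu_{\theta_h}^{\otimes2}(\mathcal A)\le u^2e^{-2\ell(h)}\mu_{\theta_0}^{\otimes2}(\mathcal A)+2e^{-\ell(h)}\langle r_h1\{r_h>u\}\rangle_{\theta_0}.$$

By (8) and (15), $\ell(h)=O_P(1)$. By (7), the last average is whp at most $2\mathbb E[r_h(Z)1\{r_h(Z)>u\}\mid\mathcal F]$. By Lemma 1, the mean of this bound tends to zero as $u\to\infty$, uniformly in $n$. Thus (18) also holds for draws from $\mu_{\theta_h}$. The assertion about $I_n$ follows.

Now take any sequence of good orbits along which $M_n\to M$, $\max|\tau_\gamma|=o(\sqrt n)$ and $\bar n_a/n\to\pi_0(a)$. Under uniform signs, Lindeberg's theorem gives $X\to N(0,M)$ in law. Also $L_n\to L$ and $nW\to\bar\lambda S_0$, so the weight $w$, as a function of $X$, converges locally uniformly to $\exp(-\frac12X^TBX)$.

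We have $\mathbb E_\varepsilon w^2\le\sqrt2$, and all moments of $X$ are bounded by Khintchine's inequality. Hence $w(1+|X|^2)$ is uniformly integrable. The law $N(0,M)$, reweighted by $\exp(-\frac12x^TBx)$, is centered normal with covariance $M^{1/2}(\mathrm{Id}+M^{1/2}BM^{1/2})^{-1}M^{1/2}$. The conditional mean of $L_nXX^TL_n^T$ on the orbit therefore tends to $V(\bar\lambda)$.

By the proof of Lemma 6, these conditional means are bounded uniformly over good orbits, and the other pairs contribute $o_P(1)$. Averaging over orbits and using (18) proves the lemma. ∎

### Part 6: Completing the proof

Let $\bar\lambda\in[\lambda_*,\infty]$, and put $V(\infty)=0$. For every fixed $h$, we have $-\nabla^2\ell(h)\to I$ in probability. If $\bar\lambda<\infty$, this follows from (13) and Lemma 8. If $\bar\lambda=\infty$, it follows from (13) and Lemma 6, because $N(z)/n\to\pi_0$ uniformly on $\Omega$.

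Taylor's formula with integral remainder, the bound (15) and bounded convergence now give

$$\ell(h)=h^T\Delta_n-\tfrac12h^TIh+o_P(1).$$

By (15) the remainders are equicontinuous, so the expansion is uniform on bounded sets. Since $U$ is convex, (15) also gives $\ell(h)\le h^T\Delta_n-c|h|^2$ whenever $\theta_h\in U$. As $\Delta_n$ is tight,

$$\sup_h\big|e^{\ell(h)}1\{\theta_h\in U\}-Q(h;\Delta_n,I)\big|=o_P(1).$$

Substituting in (6), we find that uniformly in $\theta$,

$$g(A;\theta)/G(\theta_0)=\sum_\sigma Q(h(\sigma\theta);\Delta_n,I)+o_P(1).$$

The right side is uniformly $O_P(1)$, and equals $|\mathrm{Aut}|+o_P(1)$ at $\theta_0$. Taking the ratio proves (1).

Next we identify the limit of $\Delta_n$. By (7), for each fixed $h$,

$$\mathbb E[r_h(Z)\mid\mathcal F]=e^{\ell(h)}+o_P(1)=Q(h;\Delta_n,I)+o_P(1).$$

The left side has mean one and is uniformly integrable by Lemma 1. Every subsequential limit $\Delta$ of $\Delta_n$ therefore satisfies $\mathbb Ee^{h^T\Delta}=e^{h^TIh/2}$ for all $h$. Hence $\Delta_n\to N(0,I)$ in law, and (i) is proved.

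Suppose $\bar\lambda=\infty$. By (7) and Lemma 6, the conditional covariance of $s_{\theta_0}(Z)$ given $\mathcal F$ is $o_P(1)$. The conditional Chebyshev inequality and (8) give $\Delta_n=s_{\theta_0}(Z)+o_P(1)$. Together with Lemma 1, this proves (ii).

For (iii), it remains to show that (2) fails when $\bar\lambda<\infty$. At $\theta=\theta_h$, the two expressions compared in (2) converge in law to

$$|\mathrm{Aut}|^{-1}\sum_{\sigma\in\mathrm{Aut}}Q(\sigma h;\xi,\Gamma),\qquad\xi\sim N(0,\Gamma),$$

with $\Gamma=I$ and $\Gamma=I_c$, respectively. The second moment of this variable is

$$|\mathrm{Aut}|^{-2}\sum_{\sigma,\sigma'\in\mathrm{Aut}}\exp\{(\sigma h)^T\Gamma(\sigma'h)\}.$$

Its logarithm is within $2\log|\mathrm{Aut}|$ of $\max_{\sigma\in\mathrm{Aut}}(\sigma h)^T\Gamma(\sigma h)$. Since $V\ne0$, every $h$ outside a finite union of proper subspaces has $(\sigma h)^TV(\sigma h)>0$ for all $\sigma$. For such $h$ the maximum is strictly smaller for $I$ than for $I_c$. After multiplying $h$ by a large scalar, the two second moments differ, so (2) cannot hold. This completes the proof of Theorem 1. ∎

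### Proof of Lemma 2

Whp $\phi\le v([n])\le3n$. By Lemma 3, the terms for which $(z,\theta)$ has no relabeling in $\Omega\times U$ then contribute at most $1$ to the sum. The supremum in Lemma 2 is at least $1$, and whp is at most

$$1+K!\,\frac{G(\theta_0)}{f(Z;\theta_0)}\ \sup_{\theta_h\in U}e^{\ell(h)}\ \sup_U\langle e^{v(D(z))}\rangle_\theta.$$

The first supremum is $O_P(1)$ by (8) and (15). The second is $O_P(e^{b_n})$ by (11). By (7), whp $G(\theta_0)/f(Z;\theta_0)\le1/\tilde\mu(Z)$.

At most $(nK)^k$ labelings lie within Hamming distance $k$ of $Z'$. Conditioning on $(\mathcal F,Z')$ gives, for any $k\ge0$ and $\epsilon>0$,

$$\mathbb P\big\{|D(Z')|\le k,\ \tilde\mu(Z)\le\epsilon(nK)^{-k}\big\}\le\epsilon.$$

By (T) and (10), $|D(Z')|=O_P(b_n)$. Hence $-\log\tilde\mu(Z)=O_P(1+b_n\log n)$, and the logarithm in Lemma 2 is also $O_P(1+b_n\log n)$. Under the hypotheses of the lemma,

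$$\sqrt{\lambda/n}\,(1+b_n\log n)=\sqrt\rho+\sqrt{n\lambda}\,(\log n)\,e^{-\kappa\lambda+C_1\lambda^{3/4}}\to0.\qquad∎$$
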